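\documentclass[12pt,twoside,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
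\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}

\begin{document}
\title{Classification of bounded $t$-structures for gentle algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the bounded $t$-structures on the derived category of an arbitrary gentle algebra, and more generally on the Hom-finite partially wrapped Fukaya categories of surfaces with boundary. We give a list of normal forms and determine when two of them agree. A normal form consists of a sequence of graded triangulations related by flips, and of a subset of $k^*$ for each of finitely many closed curves. Every heart is a Serre quotient of a tilt of the module category of a gentle algebra of global dimension at most two. An Appendix contains the result on lifting $t$-structures which is used in the proof.
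\end{abstract}
\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field, $A$ is a connected gentle $k$-algebra and $D^b(A)$ is the bounded derived category of its finite-dimensional modules. The algebras derived equivalent to $A$ are gentle \cite{SZ}, and they are now completely known. Avella-Alaminos and Geiss \cite{AG} introduced a combinatorial derived invariant $\phi_A$. Avella-Alaminos \cite{AA} proved it complete for non degenerate algebras with two cycles, by reducing them to normal forms through elementary transformations. The general case was settled in \cite{APS,Op}.

Module categories are only some of the abelian categories whose derived category is $D^b(A)$. For the Kronecker algebra, for instance, there is also $\operatorname{coh}\mathbb P^1$. All such categories occur as hearts of bounded $t$-structures on $D^b(A)$, and it is these $t$-structures that we classify.

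The classification was known in Dynkin type \cite{KV}, for $\mathbb P^1$ \cite{GKR}, for hereditary algebras \cite{SvR} and for discrete derived categories \cite{BPP}. For general gentle algebras, to our knowledge, only special kinds of $t$-structures have been described. Those with a heart of finite length correspond to silting objects \cite{KY}, which are given by dissections of a surface \cite{APS,CS}; there are no others in the silting-discrete case, which is determined in \cite{CJSW}. Those obtained from $\md A$ by one tilt correspond to torsion classes, classified by Chan and Demonet \cite{CD}. Flat surfaces give further examples through stability conditions \cite{HKK}.

Our answer can be outlined as follows. The indecomposable objects of $D^b(A)$ are graded curves on a surface $S$, and each angle between two curves has a degree. A \emph{frame} is a system of arcs which cuts $S$ into triangles with angles of degrees $0,0,1$, and regions along the boundary whose angles have degree at least $2$. The \emph{long side} of a triangle is the one opposite to the angle of degree $1$. Flip every arc which is long in both adjacent triangles, choosing for each new diagonal one of two gradings. The result is again a frame. Repeating this we obtain a \emph{splitting sequence} $\Delta_\bullet=(\Delta_0,\Delta_1,\dots)$. A closed curve which meets all the $\Delta_n$ only in degree $0$ is a \emph{closed leaf}. There are finitely many closed leaves $\gamma$, and each supports a family of band objects $L(\gamma,\mu)$, $\mu\in k^*$.

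Write $\langle\cX\rangle_+$ for the closure of $\cX$ under extensions and non negative shifts. Call two splitting sequences \emph{equivalent} if $\langle\bigcup_n\Delta_n\rangle_+=\langle\bigcup_n\Delta'_n\rangle_+$. In the following theorems $\cD$ is $D^b(A)$, or any of the Fukaya categories $\cW(S)$ of Section \ref{curves}.

\begin{thmI}
Let $\Delta_\bullet$ be a splitting sequence and let $P$ be any set of pairs $(\gamma,\mu)$, with $\gamma$ a closed leaf and $\mu\in k^*$. Then
\[
\cU(\Delta_\bullet,P)=\Big\langle\ \bigcup_n\Delta_n\ \cup\ \{L(\gamma,\mu)[-1]\mid(\gamma,\mu)\in P\}\ \Big\rangle_+
\]
is the aisle of a bounded $t$-structure on $\cD$, and every bounded $t$-structure on $\cD$ is of this form.

Moreover, $\cU(\Delta_\bullet,P)=\cU(\Delta'_\bullet,P')$ if and only if the sequences are equivalent and $P=P'$. Two equivalent sequences with the same first term are equal.
\end{thmI}

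So, once the first frame is fixed, the $t$-structures are parametrized freely by a sequence of binary choices and a subset of $k^*$ for each closed leaf. Theorem I is deduced from the following description of the hearts. Each frame $\Delta$ defines a gentle algebra $B_\Delta$ of global dimension at most two, and $\md B_\Delta$ is a heart in a category $\cD^+$ of which $\cD$ is a Verdier quotient.

\begin{thmII}
The heart of every bounded $t$-structure on $\cD$ contains a frame. The hearts which contain a given frame $\Delta$ are in bijection with the admissible torsion classes of $\md B_\Delta$ (Definition \ref{adm}). Each of them is the quotient of the corresponding tilt of $\md B_\Delta$ in $\cD^+$ by a Serre subcategory with finitely many simple objects.
\end{thmII}

The quotient cannot be omitted. Already for a gentle algebra with two cycles there are hearts which are not tilts of any heart of finite length (Example \ref{example}). We do not treat unbounded $t$-structures.

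Several ideas come from elsewhere. Frames imitate the triangulations of flat surfaces by saddle connections, although we use no metric. Our flips are dual to Thurston's splitting of train tracks \cite{PH}. Subsets of $k^*$ attached to closed curves appear in \cite{GKR,CD}. The Appendix is a variant of the gluing of \cite{BBD} and of the reduction of \cite{Jin}.

Section \ref{prelim} recalls the geometric model. In Section \ref{normal} we define frames and describe the hearts containing a frame. Section \ref{flips} deals with flips. In Section \ref{reduction} we find a splitting sequence inside an arbitrary heart. Theorems I and II are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Hearts and tilts}
From now on all $t$-structures are bounded. We write $\cU=\cD^{\le0}$ for the aisle, $\cV=\cD^{\ge0}$ for the coaisle and $\cH=\cU\cap\cV$ for the heart. We define $\langle\cX\rangle_-$ like $\langle\cX\rangle_+$, with non positive shifts. The class of extensions of an object of $\cX'$ by an object of $\cX$ is denoted by $\cX*\cX'$.

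Let $(\cT,\cF)$ be a torsion pair in a heart $\cA$. Then $\cF*\cT[-1]$ is a heart, called the \emph{tilt} of $\cA$, and $(\cF,\cT[-1])$ is a torsion pair in it \cite{HRS}. A heart $\cH$ is such a tilt if and only if $\cA\subset\cU\cap\cV[1]$, see \cite[Lemma 1.1.2]{Po}.

\subsection{Curves of a gentle algebra}\label{curves}
Let $S$ be a compact connected oriented surface with non empty boundary and a finite set of marked points meeting every boundary component. The interior marked points are \emph{punctures}, and $S$ carries a line field away from them. The marked points cut the boundary into \emph{boundary segments}. An \emph{arc} is a homotopically non trivial path between marked points. Closed curves are primitive. Curves are graded and are taken in minimal position.

Every counterclockwise angle from a curve $X$ to a curve $Y$ has an integer \emph{degree}. At a marked point the degrees of adjacent angles add up. At a crossing, the angles from $X$ to $Y$ and from $Y$ to $X$ have degrees $j$ and $1-j$ for some $j$. For a disc bounded by pieces of curves, with corners of degrees $d_1,\dots,d_r$, we have the index formula
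\begin{equation}\label{index}
\sum_{i=1}^r(1-d_i)=2 .
\end{equation}
If the disc has a reflex corner at a crossing, the corresponding term is $d-1$, where $d$ is the degree of the complementary angle.

Let $\cD=\cW(S)$ be the partially wrapped Fukaya category of \cite{HKK}, which we assume non zero. We also assume that the full turn around each puncture has positive degree. A puncture of degree zero would make $\cD$ Hom-infinite, and one of negative degree would exclude bounded $t$-structures.

For every gentle algebra $A$ there is such a surface with $D^b(A)\simeq\cW(S)$, see \cite{LP,OPS}. Its punctures correspond to the pairs $(0,m)$ in $\phi_A$ and have degree $m$. Reversing the orientation of $S$ replaces $\cD$ by its opposite category, so our statements have duals.

\subsection{Previous results}
We use the following facts about $\cD$.

\begin{thmA}[{\cite[Theorem 4.3]{HKK}, \cite{ALP,OPS}}]
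The category $\cD$ is Hom-finite and Krull--Schmidt, and $\Hom(X,Y[j])=0$ for $j\ll0$.
\begin{enumerate}
\item The indecomposable objects are the arcs and the bands $L(\gamma,\mu,n)$, with $\gamma$ a closed curve, $\mu\in k^*$ and $n\ge1$. The band $L(\gamma,\mu,n)$ is an iterated extension of $n$ copies of $L(\gamma,\mu):=L(\gamma,\mu,1)$.
\item Every band $L$ lies in an Auslander--Reiten triangle $L\to E\to L\to L[1]$.
\item For indecomposable $X,Y$, each angle of degree $j$ from $X$ to $Y$ contributes a non zero summand to $\Hom(X,Y[j])$, opposite angles at a crossing being counted once. The only other contributions are the identity of an arc and the morphisms between bands with the same $\gamma$ and $\mu$.
\end{enumerate}
\end{thmA}

\begin{thmB}[{\cite[Section 3]{HKK}}]
\begin{enumerate}
\item Let a set of disjoint simple arcs cut $S$ into discs, each with exactly one boundary segment. Then $\cW(S)\simeq\operatorname{per}E$, where $E$ is the graded algebra with zero differential spanned by the identities of these arcs and the angles between them. The product of two adjacent angles at a marked point is their union, and all other products of angles are zero.
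\item Let $S^+$ be obtained from $S$ by inserting new boundary segments at marked points. Then $\cW(S)$ is the Verdier quotient of $\cW(S^+)$ by the arcs parallel to the new segments.
\end{enumerate}
\end{thmB}

Let $\tilde S$ be the universal cover of $S$ minus its punctures, with deck group $\pi$. We draw it as a disc with the lifts of all marked points, called \emph{vertices}, on its boundary circle. Lifts of arcs are drawn as straight \emph{chords}. The category $\tilde\cD$ of $\tilde S$ is a union of categories of discs with finitely many marked points, that is, of derived categories of type $\mathbb A$. The next statement is the usual description of these categories, see \cite{HKK,OPS}.

\begin{thmC}
The category $\tilde\cD$ is Hom-finite and Krull--Schmidt, and its indecomposable objects are the chords.
\begin{enumerate}
\item For chords $X,Y$, the space $\bigoplus_j\Hom(X,Y[j])$ has dimension at most one, and is described by angles as in Theorem A.
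\item The morphism given by an angle from $ab$ to $ac$ at a vertex $a$ factors only through the chords $ae$ lying in this angle. Its cone is the chord $bc$, and the three morphisms of the distinguished triangle are given by the corners of the triangle $abc$.
\item There is an exact push-down functor $p:\tilde\cD\to\cD$, which sends each chord to its image, with $\Hom(pX,pY)=\bigoplus_{g\in\pi}\Hom(X,gY)$.
\end{enumerate}
\end{thmC}

\section{Normal forms}\label{normal}

\subsection{Frames}
\begin{definition}
A \emph{frame} is a finite set $\Delta$ of simple arcs, pairwise non homotopic and disjoint away from their endpoints, which cuts $S$ into discs of the following two kinds:
\begin{enumerate}
\item \emph{triangles}, bounded by three arcs, with corners of degrees $0,0,1$;
\item \emph{outer regions}, with exactly one boundary segment, in which every corner between two arcs has degree at least $2$.
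\end{enumerate}
\end{definition}

An arc of $\Delta$ may be parallel to a boundary segment. The sides of a triangle $t$ form a distinguished triangle
\[
X_t\to Y_t\to Z_t\to X_t[1].
\]
We call $Y_t$ the \emph{long side}, $X_t$ and $Z_t$ the \emph{short sides}, and the corner of degree $1$ the \emph{cusp} of $t$. Corners of outer regions are called \emph{outer corners}.

\subsection{The algebra of a frame}
Fix a frame $\Delta$. A \emph{sector} is a maximal sequence of consecutive ends of arcs at a marked point which are joined by corners of degree $0$. As punctures have positive degree, each sector has a first and a last end.

Let $B=B_\Delta$ be the algebra spanned by the identities of the arcs of $\Delta$ and the angles of degree $0$. Its arrows are the corners of degree $0$, and its relations are the compositions $X_t\to Y_t\to Z_t$. These relations do not overlap. So $B$ is a finite-dimensional gentle algebra, possibly disconnected, of global dimension at most two.

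Let $P_\delta$ and $I_\delta$ be the projective and the injective right $B$-module at $\delta\in\Delta$. For a sector $s$, let $M_s$ be the uniserial module which has the ends in $s$ as a basis and the last end as its top. If $s$ is followed by the cusp of $t$, we write $N_t:=M_s$.

\begin{lemma}\label{modules}
\begin{enumerate}
\item If the ends of $\delta$ lie in the sectors $s$ and $s'$, there is an exact sequence $0\to P_\delta\to M_s\oplus M_{s'}\to I_\delta\to0$.
\item If $s$ is not followed by a cusp, then $M_s$ is projective. For each triangle $t$ there is an exact sequence $0\to P_{X_t}\to P_{Y_t}\to P_{Z_t}\to N_t\to0$.
\item $\Hom(N_t,M_s)$ is $k$ if $s$ is followed by the cusp of $t$, and is zero otherwise. Also $\Ext^1(N_t,M_s)=0$ and $\Hom(N_t,B)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A basis of $P_\delta$ consists of the identity of $\delta$ and the ends which precede one of the two ends of $\delta$ in its sector. A basis of $I_\delta$ is given in the same way by the ends which follow. Sending the identity to the pair of ends of $\delta$ gives the sequence.

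(2) Let $Z$ be the arc of the last end of $s$, and let $R$ be the region which follows this end. Then $R$ precedes the other end of $Z$. If $R$ is an outer region, this other end is first in its sector, so $M_s=P_Z$. If $R=t$, the other end is preceded by the arrow $Y_t\to Z_t$, so the kernel of $P_{Z_t}\to N_t$ is the image of $P_{Y_t}$. In the same way the next kernel is the image of $P_{X_t}$. The map $P_{X_t}\to P_{Y_t}$ is injective because the remaining end of $X_t$ is preceded by the cusp.

(3) By (2), $\RHom(N_t,M_s)$ is a complex in degrees $0,1,2$. Its basis consists of those ends of $Z_t,Y_t,X_t$ which lie in $s$. The differential matches the two ends at each corner of degree $0$ of $t$. Thus only the ends at the cusp give cohomology: that of $Z_t$ in degree $0$, and that of $X_t$ in degree $2$. This proves the first two claims, and shows that $N_t$ is not projective. By (1), a non zero map $N_t\to P_\delta$ would be a split monomorphism, so there is none.
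\end{proof}

Let $S^+$ be obtained from $S$ by inserting a boundary segment in each cusp, and put $\cD^+=\cW(S^+)$. Every region of $\Delta$ in $S^+$ has exactly one boundary segment, so $\cD^+=\operatorname{per}E$ by Theorem B. The arrows of $E$ are the corners of degree $0$ and the outer corners, and $E^0=B$. Consider
\[
J=-\otimes^{\mathbf L}_BE:\ D^b(B)\longrightarrow\cD^+ .
\]

\begin{lemma}\label{J}
For $B$-modules $N,N'$ and $j\le1$, the map $\Ext^j_B(N,N')\to\Hom(JN,JN'[j])$ is bijective. Hence $J$ identifies $\md B$ with a heart in $\cD^+$.
\end{lemma}

\begin{proof}
An angle of positive degree in $S^+$ starts in a sector $s$, passes through at least one outer corner, and ends in a sector $s'$ which is preceded by an outer corner. So, as a $B$-bimodule, $E$ is the direct sum of $B$ and of bimodules $M'_{s'}\otimes_kM_s[-d]$ with $d\ge2$. Here $M'_{s'}$ is the uniserial left module whose basis consists of the ends in $s'$. It is projective, by the dual of Lemma \ref{modules}(2). Therefore
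\[
\RHom_E(JN,JN')=\RHom_B(N,N'\otimes^{\mathbf L}_BE)
\]
is the direct sum of $\RHom_B(N,N')$ and of copies of complexes $\RHom_B(N,M_s)[-d]$. These have cohomology only in degrees at least $2$, which proves the first claim. The second follows from \cite[1.3.13]{BBD}, since $J(\md B)$ generates $\cD^+$.
\end{proof}

The object $JN_t$ is the twisted complex formed by the three sides of $t$, that is, the arc parallel to the new boundary segment in $t$. By Theorem B, $\cD$ is the quotient of $\cD^+$ by these objects. Let $Q:\cD^+\to\cD$ be the quotient functor and put $\Psi=QJ$. Then $\Psi P_\delta=\delta$, $\Psi N_t=0$ and $\Psi(\md B)\subset\langle\Delta\rangle_+$.

\subsection{The hearts which contain a frame}
\begin{definition}\label{adm}
A torsion class $\cT$ of $\md B$ is \emph{admissible} if
\begin{enumerate}
\item $\Hom(\cT,B)=0$;
\item for every triangle $t$ we have $N_t\in\cT$, and each non zero map from a module of $\cT$ to $N_t$ is surjective with kernel in $\cT$.
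\end{enumerate}
\end{definition}

\begin{proposition}\label{bijection}
The map $\cT\mapsto\langle\Delta\cup\Psi\cT[-1]\rangle_+$ is an isomorphism of ordered sets from the admissible torsion classes to the aisles of $\cD$ whose heart contains $\Delta$. The heart attached to $\cT$ is the Serre quotient of the tilt $J\cF*J\cT[-1]$ by the simple objects $JN_t[-1]$.
\end{proposition}

\begin{proof}
By Lemmas \ref{modules} and \ref{J}, the set $\cS$ of the objects $JN_t[-1]$ satisfies the hypotheses of Proposition \ref{lift} in the Appendix. So the hearts $\cH$ of $\cD$ correspond to the hearts $\cH^+$ of $\cD^+$ in which the members of $\cS$ are simple, and the correspondence respects the inclusion of aisles.

We have $\Hom(JP_\delta,JN_t[j])=0$ for $j<0$, and $\Hom(JN_t[j],JP_\delta)=0$ for $j\ge0$. By the formulas \eqref{lifted}, $\delta\in\cH$ if and only if $JP_\delta\in\cH^+$.

Suppose that $\Delta\subset\cH$. By Lemma \ref{modules}(2), each $JM_s$ lies in $\cH^+$ or in $\cH^+[1]$. By Lemma \ref{modules}(1), each $JI_\delta$ then lies in $\cV^+[1]$. Every $B$-module has a finite projective resolution and a finite injective coresolution. Hence $J(\md B)\subset\cU^+\cap\cV^+[1]$, and $\cH^+$ is the tilt at a torsion pair $(\cT,\cF)$ of $\md B$.

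It remains to translate the conditions on such a tilt; we omit $J$. It contains all the $P_\delta$ if and only if (1) holds. It contains $N_t[-1]$ if and only if $N_t\in\cT$. The class $\cT[-1]$ is closed under subobjects in the tilt. So a map $N[-1]\to N_t[-1]$ with $N\in\cT$ is an epimorphism there if and only if $N\to N_t$ is surjective with kernel in $\cT$. For the same reason, $N_t[-1]$ is simple if and only if all non zero maps of this form are epimorphisms. This is condition (2).

Finally, the aisle of the tilt is $\langle JB\cup J\cT[-1]\rangle_+$, and $Q$ maps it onto $\langle\Delta\cup\Psi\cT[-1]\rangle_+$.
\end{proof}

\begin{corollary}\label{smallest}
\begin{enumerate}
\item $\langle\Delta\rangle_+$ is an aisle whose heart contains $\Delta$.
\item If the hearts of two aisles $\cU,\cU'$ contain $\Delta$, then $\cU'[1]\subset\cU$.
\item The union of an increasing chain of aisles whose hearts contain $\Delta$ is again such an aisle.
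\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $\cT$ be the torsion class generated by the $N_t$. Its modules are filtered by quotients of the $N_t$, so $\Hom(\cT,B)=0$ by Lemma \ref{modules}(3).

The second condition of Definition \ref{adm} is a standard property of orthogonal bricks \cite{As}. Given $0\ne f:N\to N_t$ with $N\in\cT$, take the first term $N_i$ of such a filtration of $N$ on which $f$ is non zero. The induced map $N_i/N_{i-1}\to N_t$ is bijective by Lemma \ref{modules}(3). So $f$ is surjective, and its kernel is an extension of $N/N_i$ by $N_{i-1}$. Thus $\cT$ is admissible.

For a submodule $K$ of $N_t$ we have $\Psi(N_t/K)\simeq\Psi K[1]$. Hence $\Psi\cT[-1]\subset\langle\Delta\rangle_+$, and the aisle attached to $\cT$ is $\langle\Delta\rangle_+$.

(2) We have $\cU'[1]\subset\langle\Delta\cup\Psi(\md B)\rangle_+=\langle\Delta\rangle_+\subset\cU$.

(3) The union of a chain of admissible torsion classes is admissible.
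\end{proof}

\section{Elementary transformations of frames}\label{flips}

\subsection{Flips}
An arc $Y$ of a frame is \emph{large} if it is the long side of two triangles $X_i\to Y\to Z_i$, $i=1,2$. These form a quadrilateral, whose other diagonal is the cone $D$ of $X_1\oplus X_2\to Y$. There are distinguished triangles
\begin{equation}\label{flip}
X_1\to Z_2\to D\to X_1[1],\qquad X_2\to Z_1\to D\to X_2[1].
\end{equation}
Replacing $Y$ by $D$, or by $D[-1]$, gives a new frame. We call these the two \emph{flips} at $Y$. In both cases the new arc is short in the two new triangles.

A triangle has only one long side, so the quadrilaterals of different large arcs do not overlap. We can therefore flip all large arcs at once.

\begin{definition}
A \emph{splitting sequence} is a sequence of frames $(\Delta_n)_{n\ge0}$ in which $\Delta_{n+1}$ is obtained from $\Delta_n$ by one of the two flips at each large arc. If $\Delta_n$ has no large arc, then $\Delta_{n+1}=\Delta_n$.
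\end{definition}

A large arc is an extension of two short sides, and these are not flipped. So $\Delta_n$ lies in the extension closure of $\Delta_{n+1}$.

\subsection{Closed leaves}
An indecomposable object $W$ is \emph{carried} by a frame $\Delta$ if, for all $\delta\in\Delta$,
\begin{equation}\label{carried}
\Hom(\delta,W[j])=0\ \text{ for }j<0,\qquad\Hom(W,\delta[j])=0\ \text{ for }j\le0 .
\end{equation}
By Theorem A this depends only on the curve of $W$. It means that $W$ is not a shift of an arc of $\Delta$, that angles from $\Delta$ to $W$ have degree at least $0$, and that angles from $W$ to $\Delta$ have degree at least $1$. At a crossing these degrees are then exactly $0$ and $1$.

A \emph{closed leaf} of a splitting sequence is a closed curve carried by all its frames. We fix an orientation of each closed leaf, so that the parameter $\mu$ has a meaning.

\begin{lemma}\label{segments}
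A carried curve does not enter any outer region. Each of its segments in a triangle joins the long side to a short side or to the cusp.
\end{lemma}

\begin{proof}
A segment in an outer region would cut off a disc not containing the boundary segment. The two corners of this disc on the curve contribute at most $1$ and $0$ to \eqref{index}, and the other corners contribute negatively. This is impossible.

If a segment cuts off a corner of degree $d$ of a triangle, then \eqref{index} gives $d=0$. If a segment ends at a corner, it divides this corner into angles of degrees at least $0$ and $1$, so the corner is the cusp.
\end{proof}

\begin{proposition}\label{leaves}
No arc is carried by all the frames of a splitting sequence. The closed leaves are simple and pairwise disjoint, hence finite in number.
\end{proposition}

\begin{proof}
Suppose otherwise. In $\tilde S$ we have either a chord, or two crossing lifts of closed curves, carried by all $\Delta_n$. Fix $n$. Let $Y_1,\dots,Y_m$ be the chords over $\Delta_n$ which are crossed by the given chord, respectively by both given lifts, in order.

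We have $1\le m<\infty$. For a chord this follows from Lemma \ref{segments}. Two crossing lifts run along distinct periodic lines of the dual tree, which meet in a trivalent vertex, and so have a finite non empty set of edges in common.

We claim that $Y_1$ is the long side of the triangle before it. For a chord this is Lemma \ref{segments}. Two lifts enter this triangle through different sides and both leave through $Y_1$, so the same lemma shows that $Y_1$ is not short. Likewise $Y_m$ is the long side of the triangle after it. Moreover, if $Y_l$ is short in the triangle after it, then $Y_{l+1}$ is the long side of that triangle. Consequently:
\begin{quote}
$(*)$ some $Y_l$ is large, and if $i$ is the first such index, then each of $Y_1,\dots,Y_i$ is the long side of the triangle before it.
\end{quote}

By Lemma \ref{segments}, a carried curve which enters the quadrilateral of a large chord crosses this chord. So the list for $\Delta_{n+1}$ is obtained from $Y_1,\dots,Y_m$ by either deleting each large chord or replacing it by its flip. Let $m',i'$ be the numbers for $\Delta_{n+1}$. Then $m'\le m$. If $m'=m$, the $i$-th chord of the new list is short in both adjacent triangles, so $i'<i$ by $(*)$. Thus $(m,i)$ decreases strictly in the lexicographic order at every step, which is impossible.
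\end{proof}

\section{Reduction of a $t$-structure to its normal form}\label{reduction}

In this section $\cH$ is an arbitrary heart in $\cD$, with aisle $\cU$.

\subsection{Passage to the universal cover}
\begin{lemma}\label{noband}
The truncations of an arc are direct sums of arcs.
\end{lemma}

\begin{proof}
Let $X$ be an arc, and suppose that $\iota:L\to\tau_{\le0}X$ is the inclusion of a band summand. Let $L\to E\to L$ be the Auslander--Reiten triangle. Both $L$ and $E$ lie in $\cU$. The composition $L\to X$ is not a split monomorphism, so it factors through $L\to E$. Maps from objects of $\cU$ to $X$ lift uniquely to $\tau_{\le0}X$. Hence $\iota$ factors through $L\to E$, and the latter splits, a contradiction. The case of $\tau_{\ge1}X$ is dual.
\end{proof}

\begin{lemma}\label{cover}
$\tilde\cH:=p^{-1}(\cH)$ is a heart in $\tilde\cD$.
\end{lemma}

\begin{proof}
The subcategory $\tilde\cU=p^{-1}(\cU)$ is $\pi$-invariant and closed under extensions, summands and $[1]$. Let $X\in\tilde\cD$. By Lemma \ref{noband}, $\tau_{\le0}pX=pY$ for some $Y\in\tilde\cU$. The map $pY\to pX$ has finitely many non zero components $gY\to X$.

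Their sum is a right $\tilde\cU$-approximation of $X$. Indeed, given $W\to X$ with $W\in\tilde\cU$, factor its push-down through $pY$ and take the component of the identity of $\pi$. So every object has a truncation triangle with respect to $\tilde\cU$, by \cite{KV} or \cite[Proposition 2.3]{IY}.

If $\Hom(\tilde\cU,X)=0$, then $pY\to pX$ is zero by Theorem C, so $\tau_{\le0}pX=0$. Thus $p$ is $t$-exact. As $p$ kills no non zero object, the new $t$-structure is bounded and has heart $p^{-1}(\cH)$.
\end{proof}

A chord is \emph{pure} if it lies in $\tilde\cH$ for some grading, and we always give it this grading. Angles between pure chords have non negative degree. At a crossing their degrees are therefore $0$ and $1$. Two pure chords at a vertex $b$ have \emph{the same level} at $b$ if they are equal or the angle between them has degree $0$. In that case they form angles of the same degree with any other pure chord at $b$.

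\begin{lemma}\label{corner}
Let $ab$ and $ac$ be pure chords forming an angle of degree at most $1$. Then either $bc$ is pure, or the angle has degree $0$ and there is a vertex $e\ne b,c$ such that:
\begin{enumerate}
\item $ae$ lies in the angle and is the image of the morphism given by the angle;
\item $be$ and $ec$ are pure and form an angle of degree $2$;
\item $be$ and $ab$ have the same level at $b$, and $ec$ and $ac$ have the same level at $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the degree is $1$, then $bc$ is an extension of the two chords, so it is pure. Otherwise the angle gives a morphism $f:X\to Y$ in $\tilde\cH$, say with $X=ab$ and $Y=ac$.

For each indecomposable summand $I$ of the image of $f$, the composition $X\twoheadrightarrow I\hookrightarrow Y$ is non zero. It is then a multiple of $f$, by Theorem C(1). So the image is a single chord $I$, and $I=ae$ lies in the angle by Theorem C(2).

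If $e=b$ or $e=c$, then $f$ is a monomorphism or an epimorphism, and $bc$ is pure. Otherwise the kernel of $f$ is $K=be$ and its cokernel is $C=ec$. The maps $K\to X$ and $Y\to C$ give (3). The angle at $e$ is the union of the angles $C\to I[1]$ and $I\to K[1]$, which gives (2).
\end{proof}

\subsection{Taut paths}
A path of pure chords is \emph{taut} if any two consecutive chords form an angle of degree at least $2$.

\begin{lemma}\label{taut}
Any two distinct vertices are joined by a taut path.
\end{lemma}

\begin{proof}
Sending a chord to the sum of its endpoints defines a homomorphism from $K_0(\tilde\cD)$ to the vector space over $\mathbb Z/2$ with the vertices as a basis. The class of a chord $xy$ is the alternating sum of the classes of its cohomology objects, which are sums of pure chords. So $x$ and $y$ are joined by a path of pure chords.

Among the shortest such paths, choose one with the fewest angles of degree $0$. Suppose that it has a subpath $b,a,c$ whose angle has degree at most $1$. The chord $bc$ is not pure, as the path is shortest. So we can replace $a$ by the vertex $e$ of Lemma \ref{corner}. This keeps the length and the degrees at $b$ and $c$, and it removes an angle of degree $0$, a contradiction.
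\end{proof}

\begin{lemma}\label{cross}
A taut path is embedded. If a chord of a taut path from $x$ to $y$ crosses a chord of a taut path from $x'$ to $y'$, then $xy$ crosses $x'y'$.
\end{lemma}

\begin{proof}
Consider a disc bounded by pieces of pure chords. Each corner contributes at most $1$ to \eqref{index}, and each corner between consecutive chords of a taut path contributes at most $-1$.

The first self-intersection of a taut path would give a disc in which all corners but one are of the second kind. This contradicts \eqref{index}.

Now let two taut paths cross at a point $q$, and suppose that they meet elsewhere. Follow the first path from $q$ to a nearest common point $q'$. The pieces of the two paths between $q$ and $q'$ bound a disc. By \eqref{index} it has no corners other than $q$ and $q'$. Then both pieces are the same straight segment, which is absurd. So the paths meet only at $q$, where they cross. Hence their endpoints alternate on the boundary circle.
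\end{proof}

\begin{lemma}\label{polygon}
Let $R$ be a polygon in $\tilde S$ whose sides are pure chords or boundary segments. Suppose that two chords $ab$ and $ac$ form a corner of $R$ of degree at most $1$. Then either $bc$ is pure, or the chord $ae$ of Lemma \ref{corner} is a diagonal of $R$.
\end{lemma}

\begin{proof}
Suppose that $bc$ is not pure. The path $b,e,c$ is taut, and $bc$ crosses no side of $R$. By Lemma \ref{cross}, neither $be$ nor $ec$ crosses a side of $R$.

If $e$ is not a vertex of $R$, it lies beyond some side. This side is a chord, as no vertex lies beyond a boundary segment. It must have both $b$ and $c$ as endpoints, and then $bc$ is pure, a contradiction.
\end{proof}

\subsection{The splitting sequence of a heart}
\begin{proposition}\label{frame}
Every heart contains a frame.
\end{proposition}

\begin{proof}
Take a dissection of $S$ as in Theorem B(1). Its lift is a $\pi$-invariant family of non crossing chords which connects all vertices. Replace each of these chords by a taut path with the same endpoints, equivariantly. By Lemma \ref{cross}, we obtain a $\pi$-invariant family of non crossing \emph{pure} chords which connects all vertices.

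The number of disjoint, pairwise non homotopic simple arcs on $S$ is bounded. So the family lies in a maximal $\pi$-invariant family of non crossing pure chords, which is the lift of a finite set $\Delta\subset\cH$.

Each region of $\Delta$ is a disc with at most one boundary segment. Otherwise some curve inside the region would lift to a line separating the vertices. Thus each region lifts to a polygon $R$ with trivial stabilizer. By maximality, every pure chord joining two vertices of $R$ belongs to the family.

Suppose that $R$ has a corner $b,a,c$ of degree at most $1$. By Lemma \ref{polygon} and maximality, $bc$ belongs to the family, so $R$ is the triangle $abc$. By \eqref{index} its degrees are $0,0,1$. If $R$ has no such corner, then \eqref{index} shows that it has a boundary segment, so it is an outer region.
\end{proof}

\begin{proposition}\label{sequence}
If a heart contains a frame $\Delta$, then it contains exactly one splitting sequence with $\Delta_0=\Delta$.
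\end{proposition}

\begin{proof}
It suffices to show that, for each large arc $Y$, exactly one of $D$ and $D[-1]$ lies in $\cH$. Lift the quadrilateral of $Y$ and apply Lemma \ref{polygon} to its corner $X_1\to Y\to Z_2$.

The only diagonal in this corner is $Y$. It is not the image of $X_1\to Z_2$, because $X_1\to Y$ has the non zero cokernel $Z_1$. So $D$ is pure. By \eqref{flip}, $D$ is the cone of a morphism in $\cH$. Hence it lies either in $\cH$ or in $\cH[1]$.
\end{proof}

\section{Proof of the main result}\label{proofs}

Theorem II follows from Propositions \ref{frame} and \ref{bijection}. We now prove Theorem I. Fix a splitting sequence $\Delta_\bullet$.

\medskip
\emph{Step 1. The two extreme $t$-structures.}
By Corollary \ref{smallest}(1), the subcategories $\langle\Delta_n\rangle_+$ form an increasing chain of aisles. The heart of the $n$-th one contains $\Delta_0,\dots,\Delta_n$. By Corollary \ref{smallest}(3),
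\[
\cU_{\min}:=\bigcup_n\langle\Delta_n\rangle_+
\]
is an aisle. Its heart contains each $\Delta_m$, since $\Hom(\langle\Delta_n\rangle_+[1],\Delta_m)=0$ for $n\ge m$. Dually, $\cV_{\max}:=\bigcup_n\langle\Delta_n\rangle_-$ is a coaisle whose heart contains each $\Delta_m$.

Let $\cV_{\min}$ and $\cU_{\max}$ be the other halves of these two $t$-structures. The heart of an aisle $\cU$ contains all the $\Delta_n$ if and only if
\begin{equation}\label{interval}
\cU_{\min}\subset\cU\subset\cU_{\max}.
\end{equation}
Also $\cU_{\max}[1]\subset\cU_{\min}$, by Corollary \ref{smallest}(2).

\medskip
\emph{Step 2. The objects between them.}
Put $\cG=\cV_{\min}\cap\cU_{\max}[1]$. An object lies in $\cG$ if and only if it satisfies \eqref{carried} for all $\Delta_n$. By Proposition \ref{leaves}, the indecomposable objects of $\cG$ are the bands $L(\gamma,\mu,r)$ with $\gamma$ a closed leaf. The leaves are simple and disjoint. So, by Theorem A, there are no non zero morphisms between two of these bands with different pairs $(\gamma,\mu)$.

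For a set $P$ of such pairs, let $\cG_P$ consist of the direct sums of bands belonging to $P$, and let $\cG^P$ consist of the direct sums of the other bands of $\cG$.

For $X\in\cU_{\max}$, the truncation $\tau^{\min}_{\ge1}X$ lies in $\cG[-1]$. Applying this to $\tau^{\max}_{\le0}$ of an arbitrary object, we get
\begin{equation}\label{decomp}
\cD=\cU_{\min}*\cG[-1]*\cV_{\max}[-1].
\end{equation}

\medskip
\emph{Step 3. Each set $P$ gives a $t$-structure.}
Put
\[
\cU_P=\cU_{\min}*\cG_P[-1],\qquad \cV'_P=\cG^P[-1]*\cV_{\max}[-1].
\]
By Step 2 we have $\Hom(\cU_P,\cV'_P)=0$, and by \eqref{decomp} we have $\cD=\cU_P*\cV'_P$. The inclusion $\cU_{\max}[1]\subset\cU_{\min}$ gives $\cU_P[1]\subset\cU_P$ and $\cV'_P[-1]\subset\cV'_P$.

So $\cU_P$ is the aisle of a $t$-structure. It satisfies \eqref{interval}, and is therefore bounded. By Theorem A(1) it equals $\cU(\Delta_\bullet,P)$. Note that $\cU_P\cap\cG[-1]=\cG_P[-1]$.

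\medskip
\emph{Step 4. There are no others.}
Let $\cU$ be any aisle. By Propositions \ref{frame} and \ref{sequence}, its heart contains a splitting sequence, so \eqref{interval} holds for this sequence. Truncating with respect to $\cU_{\min}$ gives
\[
\cU=\cU_{\min}*(\cU\cap\cG[-1]).
\]
The band $L(\gamma,\mu,r)$ is an iterated extension of copies of $L(\gamma,\mu)$. So the highest non zero cohomologies of the two, with respect to $\cU$, lie in the same degree. Hence one of them lies in $\cU[1]$ if and only if the other does. Thus $\cU\cap\cG[-1]=\cG_P[-1]$ for some $P$, and $\cU=\cU_P$.

\medskip
\emph{Step 5. Uniqueness.}
Let $X$ be an arc in $\cU_P$. Then $\tau^{\min}_{\ge1}X$ lies in $\cG[-1]$, so it is a sum of bands. By Lemma \ref{noband} it is zero. Hence $\cU_{\min}$ is the extension closure of the arcs in $\cU_P$. Dually, $\cV_{\max}$ is the extension closure of the arcs in the coaisle of $\cU_P$.

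So $\cU_P$ determines $\cU_{\min}$ and $\cU_{\max}$. It therefore determines the equivalence class of $\Delta_\bullet$, the closed leaves and $P$.

Conversely, equivalent sequences give the same aisle $\cU_{\min}=\cU_\emptyset$. By what we have just shown they have the same closed leaves, and then they give the same $\cU_P$ for each $P$. Both lie in the heart of $\cU_{\min}$. If they have the same first term, they are equal by Proposition \ref{sequence}. This completes the proof. \qed

\begin{example}\label{example}
Let $S_0$ be the torus with one boundary component, one marked point $v$ and the constant line field. The category $\cW(S_0)$ is known to have no heart of finite length \cite{CJS,HW}. Nevertheless it has a frame.

To see this, take the horizontal line field on $\mathbb R^2/\mathbb Z^2$. The loops in the directions $(1,1)$, $(1,2)$ and $(0,1)$, graded by their angles in $(0,\pi)$, bound two triangles of degrees $0,0,1$. Double one of these loops, put the boundary component between the two copies, and add the loop parallel to the boundary. This creates a third triangle, whose degrees are $0,0,1$ for a suitable grading of the last loop. We obtain a frame $\Delta$. By Corollary \ref{smallest}, $\langle\Delta\rangle_+$ is an aisle; let $\cH_0$ be its heart.

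Now let $A$ be the gentle algebra with quiver $1\rightrightarrows2\rightrightarrows3$ and two relations. It has two cycles and $\phi_A=[(2,4)]$, so it belongs to the degenerate case left aside in \cite{AA}. Its surface is $S_0$ with a second marked point $w$. The category $D^b(A)$ is generated by $\cW(S_0)$ and an exceptional arc $W$ from $v$ to $w$ with no morphisms to $\cW(S_0)$.

Grade $W$ so that all angles from $\Delta$ to $W$ have degree at least $2$. Then $\cH_0\times\add W$ is a heart in $D^b(A)$. Every tilt of it contains a heart of $\cW(S_0)$ as an exact abelian subcategory, so it does not have finite length. Thus $\cH_0\times\add W$ is not a tilt of any heart of finite length.
\end{example}

\section*{APPENDIX}
\section{Lifting $t$-structures along a quotient by simple objects}

Let $\cC$ be a Hom-finite triangulated $k$-category in which $\Hom(X,Y[j])=0$ for $j\ll0$, for all objects $X,Y$. Let $\cS$ be a finite set of objects with endomorphism ring $k$. Assume that $\Hom(N,N')=0$ for distinct $N,N'\in\cS$, and that $\Hom(N,N'[j])=0$ for all $N,N'\in\cS$ when $j<0$ or $j=1$.

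The triangulated subcategory $\cN$ generated by $\cS$ has a $t$-structure with heart $\add\cS$. Let $Q:\cC\to\cC/\cN$ be the quotient functor. We do not assume that $Q$ has adjoints.

\begin{proposition}\label{lift}
The functor $Q$ induces a bijection from the $t$-structures on $\cC$ in whose heart $\cH^+$ the members of $\cS$ are simple, to the $t$-structures on $\cC/\cN$. The heart of the image is the Serre quotient $\cH^+/\add\cS$. The inverse sends $(\cU,\cV)$ to
\begin{equation}\label{lifted}
\begin{aligned}
\cU^+&=\{X\mid QX\in\cU,\ \Hom(X,\cN^{\ge1})=0\},\\
\cV^+&=\{X\mid QX\in\cV,\ \Hom(\cN^{\le-1},X)=0\}.
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
We first show that each $X\in\cC$ lies in a triangle
\begin{equation}\label{approx}
N\to X\to X',\qquad N\in\cN^{\le0},\quad\Hom(\cN^{\le0},X')=0 .
\end{equation}
Let $j$ be maximal with $\Hom(\cS[j],X)\ne0$, if there is such a $j$. If $j\ge0$, replace $X$ by the cone of the universal map from $\add\cS[j]$ to $X$. Since $\Hom(\cS,\cS[1])=0$, this lowers $j$. After finitely many steps we obtain \eqref{approx}. Dually, there is a triangle $X''\to X\to N'$ with $N'\in\cN^{\ge1}$ and $\Hom(X'',\cN^{\ge1})=0$.

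Let $(\cU,\cV)$ be given. The classes \eqref{lifted} are closed under extensions and under the required shifts. A map from $X\in\cU^+$ to $Y\in\cV^+[-1]$ is killed by $Q$, so it factors through some $N\in\cN$. The map $X\to N$ factors through $\tau_{\le0}N$, which has no non zero map to $Y$. Hence $\Hom(\cU^+,\cV^+[-1])=0$.

Let $X\in\cC$. Represent $QX\to\tau_{\ge1}QX$ by a morphism $X\to X_1$ in $\cC$. By \eqref{approx} we may assume that $X_1\in\cV^+[-1]$. Let $Y$ be the fibre of this morphism, so that $QY\in\cU$, and take the dual triangle $Y''\to Y\to N'$. Then $Y''\in\cU^+$. The cone of $Y''\to X$ is an extension of $X_1$ by $N'$, so it lies in $\cV^+[-1]$.

Thus \eqref{lifted} is a $t$-structure. It is bounded because $(\cU,\cV)$ is bounded and morphisms vanish in very negative degrees. The functor $Q$ is $t$-exact and essentially surjective, so the image of this $t$-structure is $(\cU,\cV)$. The kernel of $Q$ on the heart is $\add\cS$. This is then a Serre subcategory, so the members of $\cS$ are simple.

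Conversely, let the members of $\cS$ be simple in a heart $\cH^+$ of $\cC$. Then $\add\cS$ is a Serre subcategory, and $\cN$ consists of the objects with cohomology in it. Let $X\in\cC^{\le0}$ and $Y\in\cC^{\ge1}$. Represent a morphism $QX\to QY$ by $X\to Y'\leftarrow Y$, where the second map has its cone in $\cN$. Then $\tau_{\le0}Y'\in\cN$, so we may replace $Y'$ by $\tau_{\ge1}Y'$, and the morphism is zero.

Hence the image of the $t$-structure is a $t$-structure. Its heart is $\cH^+/\add\cS$ by \cite[Proposition 2.20]{AGH}. The original aisle and coaisle are contained in the classes \eqref{lifted} built from this image, so they coincide with them.
\end{proof}

\end{document}
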